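# Overlapping local certificates: quartic convergence of the sum-of-squares hierarchy on all polytopes and on high-dimensional spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the convergence exponent of the sum-of-squares (SOS) hierarchy for linearly constrained polynomial optimization. On every polytope, the level-$k$ error is $O(k^{-4})$ for Schmüdgen certificates and $O(k^{-4}\log^4k)$ for Putinar certificates, and the exponent 4 is optimal. The best previous bound for general polytopes was $O(k^{-2})$. On the sphere in $\mathbb R^n$, the same method improves the Fang–Fawzi bound $(n/k)^2$ to $(n/k)^4$, up to an iterated logarithm and uniformly in $n$. We also prove a conjecture of Baldi and Kočvara. The method resembles the overlapping decision rules of Bertsimas, Shtern and Sturt.

## 1. The problem and the results

Let $S=\{x\in\mathbb R^n:g_1(x)\ge0,\dots,g_m(x)\ge0\}$ be compact. The Putinar and Schmüdgen cones of level $k$ are

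$$\mathcal Q_k=\Big\{\sigma_0+\sum_i\sigma_ig_i\Big\},\qquad \mathcal T_k=\Big\{\sum_{I\subseteq[m]}\sigma_I\prod_{i\in I}g_i\Big\},$$

where every $\sigma$ is SOS and every summand has degree at most $2k$. The module $\mathcal Q=\bigcup_k\mathcal Q_k$ is *Archimedean* if it contains $R-|x|^2$ for some $R$. For $p\ge0$ on $S$ and $\mathcal C\in\{\mathcal Q,\mathcal T\}$, put

$$\varepsilon_k(p,\mathcal C)=\inf\{\varepsilon\ge0:p+\varepsilon\in\mathcal C_k\}.$$

For $p=f-\min_Sf$, this is the error of the Lasserre–Parrilo hierarchy in minimizing $f$.

### Best previous results

Fang and Fawzi [4] proved the relative error bound $C_d(n/k)^2$ for forms of degree $d$ on the sphere, when $k\ge C_dn$. For $\mathcal Q$ on the cube, Baldi and Slot [5] proved $O(1/k)$ and $\Omega(k^{-8})$, and Gribling et al. [6] proved $O(k^{-2}\log^3k)$. Tran and Toh [7] proved $O(1/k)$ for $\mathcal T$ on polytopes.

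The state of the art is the October 2026 announcement of Blomenhofer et al. [2], whose main theorems are certified in Lean. It gives these worst-case rates:

- $\Theta(k^{-2}\log^4k)$ for Archimedean $\mathcal Q$, and $\Theta(k^{-2}\log^2k)$ for $\mathcal T$.
- $\Theta(k^{-2})$ for Archimedean $\mathcal Q$ when the constraints have Łojasiewicz exponent 1.
- $\Theta(k^{-4})$ for Archimedean $\mathcal Q$ when the active gradients are everywhere linearly independent (LICQ).

The concurrent preprint [3] also concerns sharp Putinar degree bounds. I could not consult its text, so my comparisons are with [2], which leaves three questions open.

1. **Polytopes.** LICQ fails on every non-simple polytope, such as an $\ell_1$-ball in dimension at least 3. Linear systems have Łojasiewicz exponent 1, so [2] gives $O(k^{-2})$. What is the true exponent?
2. **Dimension.** No dependence on $n$ is given for the quartic bounds in [2]. Does quartic convergence already hold at the Fang–Fawzi scale, where $k$ is proportional to $n$?
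3. **The Baldi–Kočvara conjecture,** reported in [2]. If $g_1,g_2$ intersect transversally and generate an Archimedean module, is the Putinar error of $g_1g_2$ of order $k^{-4}$?

### New results

Write $\|p\|_S=\max_S|p|$.

**Theorem 1 (all polytopes).** Let affine functions $g_1,\dots,g_m$ define a nonempty polytope $P$. There are $C,k_0$, depending only on $g$ and $d$, such that every $p\ge0$ on $P$ of degree at most $d$ satisfies

$$\varepsilon_k(p,\mathcal T)\le C\,\frac{\|p\|_P}{k^4},\qquad \varepsilon_k(p,\mathcal Q)\le C\,\frac{\|p\|_P\log^4k}{k^4}\qquad(k\ge k_0).$$

If $\dim P\ge4$, some fixed quartic has $\varepsilon_k(p,\mathcal T)=\Omega(k^{-4})$. If $\dim P\ge2$, some fixed quadratic has $\varepsilon_k(p,\mathcal Q)=\Omega(k^{-4})$.

For the sphere, described by $\pm(1-|x|^2)\ge0$, level $k$ consists of the polynomials of degree at most $2k$ that agree on the sphere with a sum of squares of polynomials of degree at most $k$.

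**Theorem 2 (the sphere, uniformly in the dimension).** There is $C_d$, depending only on $d$, such that for all $n\ge3$, all $k\ge C_dn$, and all $p\ge0$ on $S^{n-1}$ of degree at most $d$,

$$\varepsilon_k(p,\mathcal Q)\le C_d\,\Gamma^2\Big(\frac nk\Big)^4\|p\|_{S^{n-1}},\qquad \Gamma=\log\big(2+\min\{n,\log(k/n)\}\big).$$

For each $n\ge5$, some fixed quartic has error $\Omega(k^{-4})$.

Thus level $O_d\big(n\,\varepsilon^{-1/4}\sqrt{\log\log(1/\varepsilon)}\big)$ suffices for small relative error $\varepsilon$, compared with $O_d(n\,\varepsilon^{-1/2})$ in [4].

**Theorem 3 (the Baldi–Kočvara conjecture).** Suppose $g_1,g_2$ generate an Archimedean module and have a common zero at which their gradients are independent. Then $\varepsilon_k(g_1g_2,\mathcal Q)=\Theta(k^{-4})$.

I do not know whether the factor $\log^4k$ in Theorem 1 or the factor $\Gamma^2$ in Theorem 2 can be removed. No proof below uses [2].

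### The idea

Bertsimas, Shtern and Sturt [1] replace one global decision rule by a separate simple rule on a small ball around each data point. The balls overlap, and the rules need not agree. The average loss vanishes as the balls shrink. They handle the boundary of an arbitrary polyhedron by convex combinations and Hoffman's bound.

Our treatment of positivity certificates is similar. We draw "data points" from a feasible solution of the moment relaxation, using a polynomial kernel. Around each point we give a separate bounded-degree proof, with a loss of fourth order in the radius. Then we average. The local proofs need not depend continuously on the point, so no smooth choice of Lagrange multipliers, and no constraint qualification, is required.

Reweighting pseudo-moments by squares is a standard technique; see [8]. Our local estimates are relatives of the derivative estimates behind the Fefferman–Phong inequality [9].

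## 2. Preliminaries

We write $X\lesssim Y$ for $X\le CY$. Each section specifies what $C$ may depend on.

A *state* on $\mathcal C_k$ is a linear functional $L$ on polynomials of degree at most $2k$ that is nonnegative on $\mathcal C_k$ and has $L(1)=1$. Cauchy–Schwarz applies to the forms $L(qq')$ and $L(g_iqq')$.

**Duality.** Suppose $S$ is a full-dimensional polytope or a sphere, and $k\ge\deg p$. If $L(p)\ge-\varepsilon$ for every state $L$, then $p+\varepsilon\in\mathcal C_k$.

Indeed, the cone is closed as a cone of functions on $S$, because integrating a certificate over $S$ bounds its Gram matrices. A nonnegative functional with $L(1)=0$ has $L(p)=0$ by Cauchy–Schwarz. The separation theorem now gives the claim.

**Three-point identity.** For a cubic $F(v)=F_0+F_1(v)+A(v,v)+T(v,v,v)$, with $A,T$ symmetric multilinear forms,

$$\tfrac13F(2v)+\tfrac23F(-v)=F_0+2A(v,v)+2T(v,v,v).\tag{1}$$

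**Polarization.** Suppose $\|\cdot\|$ is a norm and $|T(v,v,v)|\le\|v\|\,|v|^2$ for all $v$. Evaluating at $x\pm y\pm z$ gives, with an absolute constant,

$$|T(x,y,z)|\lesssim\|x\|+\|y\|+\|z\|\qquad(|x|=|y|=|z|=1).\tag{2}$$

**Univariate certificates.** By the Markov–Lukács theorem, a polynomial $s\ge0$ on $[0,1]$ has the form $\sigma_0+t(1-t)\sigma_1$ with $\sigma_0,\sigma_1$ SOS. Also $t(1-t)=t(1-t)^2+(1-t)t^2$. Hence

$$h,\,1-h\in\mathcal Q\quad\Longrightarrow\quad s(h)\in\mathcal Q,\tag{3}$$

with a certificate of degree $\deg s\cdot\deg h+O(1)$.

## 3. The local estimate on a polytope

In Sections 3 and 4, constants depend only on $g$ and $d$.

By Farkas' lemma, every affine function that is nonnegative on $P$ is a nonnegative combination of $1,g_1,\dots,g_m$. If an affine $h$ vanishes on $P$, then $hq=\frac14h(q+1)^2-\frac14h(q-1)^2\in\mathcal Q$ for every polynomial $q$. So a level-$k$ certificate on the affine hull of $P$ lifts to one of level $O(k)$.

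We may therefore assume that $P$ is full-dimensional and that no $g_i$ is identically zero. After rescaling, $P\subseteq[0,1]^n$, and $0\le g_i\le1$ and $0\le p\le1$ on $P$.

By (3), $1-x_j^2\in\mathcal Q$. Removing one factor $x_j^2$ at a time gives $\Lambda(x^{2\alpha}\sigma)\le\Lambda(\sigma)$ for every state $\Lambda$ and SOS $\sigma$, when degrees permit. Consequently

$$\Lambda(q^2\sigma)\lesssim\Lambda(\sigma)\quad\text{if $q$ has bounded degree and bounded coefficients.}\tag{4}$$

The first lemma splits a direction with little room into two directions, each of which has constant room on one side.

**Lemma 4.** Suppose $a\pm tu\in P$, where $t>0$ and $|u|\lesssim1$. Then $u=v^+-v^-$, where $|v^\pm|\lesssim1$ and $a+\tau v^\pm\in P$ for all $-t\le\tau\le c$. Here $c>0$ is a constant.

*Proof.* Write $a+tu=\sum_\xi\lambda^+_\xi\xi$ as a convex combination of the vertices $\xi$ of $P$. Hoffman's bound [10] says that the distance to the nonempty solution set of a linear system is at most a constant times the violation, uniformly in the right-hand side. It gives convex weights $\lambda^-$ representing $a-tu$ with $\|\lambda^+-\lambda^-\|_1\lesssim t$.

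Let $\nu^\pm$ be the positive and negative parts of $\lambda^+-\lambda^-$. Put $v^\pm=\frac1{2t}\sum_\xi\nu^\pm_\xi(\xi-a)$. Then $v^+-v^-=u$, $|v^\pm|\lesssim1$, and

$$a+\tau v^\pm=\Big(1-\frac{\tau\|\nu^\pm\|_1}{2t}\Big)a+\frac\tau{2t}\sum_\xi\nu^\pm_\xi\xi.$$

For $0\le\tau\le c$ this is a convex combination. For $-t\le\tau\le0$, expand $a$ with the weights $(\lambda^++\lambda^-)/2\ge\nu^\pm/2$. All resulting weights are again nonnegative. ∎

**Lemma 5 (local estimate).** Let $\Lambda$ be a state on $\mathcal Q_{d+4}$, let $z\in[0,1]^m$, and let $\delta>0$. Define $\eta>0$ by

$$\eta^4=\delta^4+\sum_{i=1}^m\frac{\Lambda\big((g_i-z_i)^4\big)}{(z_i+\delta^2)^2}.$$

Then $\Lambda(p)\ge-C\eta^4$.

*Proof.* By (4), $|\Lambda(p)|\lesssim1$, so we may assume $\eta\le1$.

**Step 1: recentre.** Put $a=\Lambda(x)$ and $\mu_i=g_i(a)=\Lambda(g_i)\ge0$. Then $a\in P$. Cauchy–Schwarz gives

$$|\mu_i-z_i|\le\eta\sqrt{z_i+\eta^2}\le z_i/2+\eta^2,$$

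so $z_i\le2\mu_i+2\eta^2$. The inequality $(s+t)^4\le8s^4+8t^4$ has an SOS proof. Therefore

$$\Lambda\big((g_i-\mu_i)^4\big)\lesssim\eta^4(\mu_i+\eta^2)^2.\tag{5}$$

**Step 2: choose coordinates.** Scan the constraints in order of increasing $\mu_i$. Keep one whenever its linear part is independent of those already kept. Since $P$ is bounded, we keep $n$ constraints. Call them $g_1,\dots,g_n$, and use their linear parts as coordinates for displacements from $a$. Only finitely many coordinate systems can arise, so all constants remain uniform.

The linear part of any $g_i$ involves only coordinates $b$ with $\mu_b\le\mu_i$. Hence there is a constant $c_0>0$ such that

$$a+v\in P\quad\text{whenever }|v_b|\le2c_0\mu_b\text{ for all }b.\tag{6}$$

Let $\Delta=x-a$, so that $\Delta_b=g_b-\mu_b$ and $\Lambda(\Delta)=0$. Call a coordinate $b$ *far* if $\mu_b\ge H\eta^2$, and *near* otherwise. The constant $H\ge1$ is fixed in Step 4.

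For far $b$, put $w_b=\sqrt{\mu_b}$ and $Y_b=\Delta_b/w_b$. Write $\Delta=WY+N$, where $W=\operatorname{diag}(w_b)$ and $N$ is the near part. By (5),

$$\Lambda(|\Delta|^4)\lesssim\eta^4,\qquad\Lambda(|Y|^4)\lesssim\eta^4,\qquad\Lambda(|N|^2)\lesssim\eta^4.\tag{7}$$

The constant for $Y$ does not depend on $H$.

**Step 3: expand.** Write

$$p(a+v)=F_0+F_1(v)+F_2(v,v)+F_3(v,v,v)+O(|v|^4).$$

All coefficients are bounded, and $F_0\ge0$. Let $A$ and $T$ be $F_2$ and $F_3$ with $W$ applied to each argument.

By Cauchy–Schwarz, (4) and (7), each monomial in $\Delta$ of degree between 4 and $d$ has $\Lambda$-value $O(\eta^4)$. The same holds for quadratic monomials with two near factors, and for cubic monomials with at least one. Thus

$$\Lambda(p)\ge F_0+\Lambda A(Y,Y)+\Lambda T(Y,Y,Y)+2\Lambda F_2(N,WY)-C\eta^4.\tag{8}$$

Apply (1) at $\pm Wy$, and use (6) and $p\ge0$ on $P$. This gives

$$2|T(y,y,y)|\le F_0+2A(y,y)+C|y|^4\quad\text{if }|y_b|\le c_0w_b\text{ for all far }b.\tag{9}$$

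**Step 4: the quadratic term.** Let $e_j$ be orthonormal eigenvectors of $\Lambda(YY^{\mathsf T})$, with eigenvalues $s_j^2$, where $0\le s_j\lesssim\eta$. Put $Z_j=\langle Y,e_j\rangle$ and

$$E=F_0+\eta^4+\sum_js_j^2|A(e_j,e_j)|.$$

Fix $H$ so large that (9) applies to every $y=\sqrt{2n}\,s_je_j$. It gives $s_j^2A(e_j,e_j)\ge-F_0/(4n)-C\eta^4$. Therefore

$$F_0+\Lambda A(Y,Y)\ge E/2-C\eta^4.\tag{10}$$

We will show that the cubic and mixed terms in (8) are $O(\eta^2\sqrt E)$. This proves the lemma, because $E/2-C\eta^2\sqrt E\ge-C^2\eta^4/2$.

Applying (9) with $|y|=c_0\eta$ shows that $A\succeq-C(E/\eta^2)I$. So for a suitable constant $C_1$,

$$\|y\|^2:=A(y,y)+C_1(E/\eta^2)|y|^2\ \ge\ (E/\eta^2)|y|^2$$

defines a norm. It satisfies $\|e_j\|\lesssim\sqrt E/s_j$ when $s_j>0$.

We also need a truncation. Suppose $|y|=1$ and $R\ge\|y\|$. Let $y'$ be $y$ with the coordinates satisfying $w_b<R$ set to zero. Then

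$$\eta^4,\,F_0\le E\le R^4,\qquad |W(y-y')|\le R,\qquad A(y',y')\lesssim R^2,\qquad R|y'_b|\le w_b.\tag{11}$$

The first assertion follows from $R^2\ge E/\eta^2\ge\sqrt E$. For the third, $\|y-y'\|^2\lesssim|W(y-y')|^2+E/\eta^2\lesssim R^2$, so $\|y'\|\lesssim R$. The other two are immediate.

**Step 5: the cubic term.** Take $|y|=1$ and $R=\|y\|$. Applying (9) to $c_0Ry'$ and using (11) gives $|T(y',y',y')|\lesssim R$. Replacing $y'$ by $y$ changes this value by $O(R)$. By homogeneity, $|T(y,y,y)|\lesssim\|y\|\,|y|^2$ for all $y$.

Put $s=\min(s_i,s_j,s_l)$. Cauchy–Schwarz gives $|\Lambda(Z_iZ_jZ_l)|\lesssim s\eta^2$. If $s>0$, then (2) gives $|T(e_i,e_j,e_l)|\lesssim\sqrt E/s$. Multiplying and summing yields

$$|\Lambda T(Y,Y,Y)|\lesssim\eta^2\sqrt E.$$

**Step 6: the mixed term.** Let $b$ be near, with coordinate vector $u_b$. By (7), $|\Lambda(\Delta_bZ_j)|\lesssim\eta^2s_j$. Since $\Lambda(Z_j)=0$ and $\Lambda(g_b^2)\lesssim\eta^4$, we also have

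$$|\Lambda(\Delta_bZ_j)|^2=|\Lambda(g_bZ_j)|^2\le\mu_b\Lambda(g_bZ_j^2)\le\mu_b\sqrt{\Lambda(g_b^2)\Lambda(Z_j^4)}\lesssim\mu_b\eta^4.$$

Hence $|\Lambda(\Delta_bZ_j)|\lesssim\eta^2\min(s_j,\sqrt{\mu_b})$. The mixed term is twice the sum of the products $F_2(u_b,We_j)\Lambda(\Delta_bZ_j)$. It therefore suffices to prove, for $\mu_b>0$ and $|y|=1$, that

$$|F_2(u_b,Wy)|\lesssim R:=\|y\|+\sqrt{E/\mu_b}.\tag{12}$$

This is trivial if $R\ge1$, so assume $R<1$. By (6) and Lemma 4, $u_b$ is a difference of two bounded vectors $v$, each satisfying $a+\tau v\in P$ for $-c_0\mu_b\le\tau\le c$. Fix one of them. From $p(a-c_0\mu_bv)\ge0$ we obtain the upper bound

$$F_1(v)\le C(F_0/\mu_b+\mu_b)\lesssim R^2.$$

Put $\alpha=cR^2/2$ and $\beta=c_0R$. By (6) and (11), the points $a\pm2\beta Wy'$ lie in $P$. So does $a+2\alpha v$. By convexity, $a+\alpha v\pm\beta Wy'$ and $a\mp\beta Wy'$ lie in $P$. Add the values of $p$ at these two points. The terms $F_1(Wy')$ and $T(y',y',y')$ cancel, leaving

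$$0\le2F_0+\alpha F_1(v)+2\beta^2A(y',y')\pm2\alpha\beta F_2(v,Wy')+CR^4.$$

Every term other than the signed one is at most $CR^4$. Hence $|F_2(v,Wy')|\lesssim R$. By (11) the same bound holds with $y$ in place of $y'$. This proves (12) and the lemma. ∎

## 4. Averaging: the upper bounds of Theorem 1

Let $\ell\ge2$ and $\delta=1/\ell$. Write $t=\sin^2(\theta/2)$ and $z=\sin^2(\zeta/2)$, with $\theta,\zeta\in[0,\pi]$. Integrals in $\zeta$ use the uniform probability measure.

**Lemma 6.** There are polynomials $K(t,\zeta)$ in $t$, nonnegative on $[0,1]$, such that for $t\in[0,1]$

$$1-\delta^4\le M(t):=\int K\,d\zeta\le1,\qquad U(t):=\int K\,\frac{(t-z)^4}{(z+\delta^2)^2}\,d\zeta\lesssim\delta^4.$$

They can be chosen in either of two ways:

- **(a)** $K$ has degree $O(\ell)$, and $M\equiv1$.
- **(b)** $K$ has degree $O(\ell\log\ell)$, and $K(\cdot,\zeta)$ is SOS.

*Proof.* (a) Let $J(\theta)$ be the multiple of $(\sin(\ell\theta/2)/\sin(\theta/2))^{10}$ with mean 1. Put $K=\frac12(J(\theta-\zeta)+J(\theta+\zeta))$. This is an even trigonometric polynomial in $\theta$, hence a polynomial in $t$, and $M\equiv1$. Moreover,

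$$K\lesssim\ell(1+\ell|\theta-\zeta|)^{-10},\qquad K\gtrsim\ell\ \text{ when }|\theta-\zeta|\le1/\ell.$$

Since $|\sqrt t-\sqrt z|\le|\theta-\zeta|$, we have $(t-z)^4/(z+\delta^2)^2\lesssim\delta^4(1+\ell|\theta-\zeta|)^8$. Integrating bounds $U$.

(b) We square and renormalize; squared kernels are also used in [6]. Choose $C$ so that $K_0=K^2/(C\ell)\le K$ on $[0,1]$. Then $M_0=\int K_0\,d\zeta$ lies in $[c,1]$ there, for a constant $c>0$. Use the kernel

$$K_0\sum_{j=0}^{2r}(1-M_0)^j.$$

A geometric sum of even degree is positive on $\mathbb R$, so this univariate polynomial is SOS. It is at most $K/c$ on $[0,1]$, and its integral is $1-(1-M_0)^{2r+1}$. Take $r=\lceil C\log\ell\rceil$. ∎

Let $L$ be a state on $\mathcal T_k$ or on $\mathcal Q_k$. In the first case use kernel (a) with $\ell=\lfloor ck\rfloor$. In the second use kernel (b) with $\ell=\lfloor ck/\log k\rfloor$. For a small constant $c$ and large $k$, all certificates below have degree at most $2k$.

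For $\zeta\in[0,\pi]^m$ put $K_\zeta=\prod_iK(g_i,\zeta_i)$. In case (a), $K_\zeta$ lies in the Schmüdgen cone by (3). In case (b), it is SOS. Either way, the functional $q\mapsto L(K_\zeta q)$ is nonnegative on $\mathcal Q_{d+4}$. Normalizing it and applying Lemma 5 gives

$$L(K_\zeta p)\ge-C\Big(\delta^4L(K_\zeta)+\sum_i\frac{L\big(K_\zeta(g_i-z_i)^4\big)}{(z_i+\delta^2)^2}\Big).$$

This also holds if $L(K_\zeta)=0$, since then $L(K_\zeta p)=0$. Write $M_i=M(g_i)$ and integrate over $\zeta$:

$$L\Big(p\prod_iM_i\Big)\ge-C\Big(\delta^4L\Big(\prod_iM_i\Big)+\sum_iL\Big(U(g_i)\prod_{j\ne i}M_j\Big)\Big).$$

Each $M_i$ is SOS. By (3), we may replace $U(g_i)$ on the right by $C\delta^4$, and then replace the factors $M_j$ by 1, one at a time. The right side is therefore at least $-C\delta^4$.

Finally, $1-\prod_iM_i=\sum_i(1-M_i)\prod_{j<i}M_j$. Cauchy–Schwarz and the same replacement argument give

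$$\Big|L\Big(p(1-M_i)\prod_{j<i}M_j\Big)\Big|^2\le L(p^2)\,L\Big((1-M_i)^2\prod_{j<i}M_j^2\Big)\lesssim\delta^8.$$

So $L(p)\ge-C\ell^{-4}$. Duality gives both upper bounds of Theorem 1. ∎

## 5. The sphere: the upper bound of Theorem 2

In this section, constants depend **only on $d$**. Let $S=S^{n-1}$, with its uniform probability measure, and assume $0\le p\le1$ on $S$. Put $\ell=\lfloor k/2\rfloor$ and $\delta=7n/\ell$. By choosing $C_d$ large, we may assume that $\delta$ is smaller than any given constant.

### 5.1 A kernel with small fourth moment

**Lemma 7.** There is a polynomial $\varphi$ of degree at most $\ell$ such that $K(x,z)=\varphi(\langle x,z\rangle)^2$ satisfies, for all $x\in S$,

$$\int K(x,z)\,dz=1,\qquad\int K(x,z)\,|x-z|^4\,dz\le\delta^4.$$

*Proof.* Let $\lambda=(n-2)/2$. The Gegenbauer polynomials $C_\ell^\lambda$ are orthogonal for the law of $\langle x,z\rangle$. The function $y(\theta)=\sin^\lambda\theta\;C_\ell^\lambda(\cos\theta)$ satisfies [11, §4.7]

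$$y''+\Big((\ell+\lambda)^2+\frac{\lambda(1-\lambda)}{\sin^2\theta}\Big)y=0.$$

On $[2n/\ell,7n/\ell]$ we have $\sin\theta\ge n/\ell$, so the coefficient of $y$ exceeds $\ell^2/4$. This interval is longer than $4\pi/\ell$, so Sturm comparison gives two zeros in it. Let $t_1,t_2$ be their cosines.

Take $\varphi$ proportional to $C_\ell^\lambda(t)/((t-t_1)(t-t_2))$, normalized so that $\int K=1$. Gauss quadrature at the zeros of $C_\ell^\lambda$ has positive weights and is exact through degree $2\ell-1$. It therefore computes the integrals of $\varphi^2$ and $(2-2t)^2\varphi^2$ exactly. Only the nodes $t_1,t_2$ contribute, and there $2-2t\le\delta^2$. ∎

### 5.2 Factoring a cubic form

**Lemma 8.** Let $B\succ0$ have spectrum meeting at most $J$ intervals $(2^{i-1},2^i]$. Suppose $|T(v,v,v)|\le|Bv|\,|v|^2$ for all $v$. Then there is a homogeneous quadratic map $G$ with

$$T(v,v,v)=2\langle Bv,G(v)\rangle,\qquad|G(v)|\lesssim\log(2J)\,|v|^2.$$

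*Proof.* Let $V_1,\dots,V_J$ be the spectral subspaces of these intervals, in decreasing order of eigenvalue. Subscripts denote projections onto these subspaces or their sums.

Suppose $x\in V_{\le j}$ and $y,z\in V_{\ge j}$. Then $|x||By|\le2|Bx||y|$, and similarly for $z$. So (2) gives

$$|T(x,y,z)|\lesssim|Bx|\,|y|\,|z|.\tag{13}$$

Define

$$\Phi(x,v)=\sum_jT(x_j,v_j,v_j+3v_{>j})+3\sum_{j<l}T(x_j,v_l,v_l+2v_{>l}).$$

Telescoping shows that $\Phi(v,v)=T(v,v,v)$. By (13) and Cauchy–Schwarz, the first sum is $O(|Bx||v|^2)$.

For the second sum we use the Rademacher–Menshov decomposition. The pairs $j<l$ are partitioned into rectangles $I\times I'$, where $I$ and $I'$ are the left and right halves of a dyadic interval of indices. The sum over one rectangle telescopes to $T(x_I,v_{I'},v_{I'}+2v_{>I'})$. By (13), this is $O(|Bx_I||v_{I'}||v|)$.

At each dyadic level the intervals are disjoint, so that level contributes $O(|Bx||v|^2)$. There are $\lceil\log_2J\rceil$ levels. Define $G$ by $2\langle Bx,G(v)\rangle=\Phi(x,v)$. ∎

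### 5.3 The local estimate

Let $L$ be a state of level $k$. For $z\in S$ with $L(K(\cdot,z))>0$, put

$$\Lambda(q)=\frac{L(K(\cdot,z)q)}{L(K(\cdot,z))},\qquad\kappa=\delta^4+\Lambda(|x-z|^4).$$

Then $\Lambda$ is a state of level $\ell$. We will prove

$$\Lambda(p)\ge-C\Gamma^2\kappa.\tag{14}$$

Multiply (14) by $L(K(\cdot,z))$ and integrate over $z$. Points where this weight is zero contribute nothing. The integrals in Lemma 7 are constant in $x$, so we obtain $L(p)\ge-2C\Gamma^2\delta^4$. Duality then gives the upper bound of Theorem 2.

**Step 1: pointwise bounds pass to $\Lambda$.** Let $D=\max(d,4)$. We claim that for polynomials $r$ of degree at most $D$,

$$|r(x)|\le|x-z|^4+\kappa\ \text{ on }S\quad\Longrightarrow\quad|\Lambda(r)|\lesssim\kappa.\tag{15}$$

The proof is a weighted version of the kernel inversion in [4]. Put $\eta=C_2\delta\le1$, with $C_2$ a large constant, and $w(x)=|x-z|^4+\kappa+\eta^4$. Give the polynomial functions of degree at most $D$ on $S$ the norm $\|r\|_w=\max_S|r|/w$. By the Funk–Hecke formula, the integral operator $\mathcal K$ with kernel $K$ preserves this space.

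Suppose $\|r\|_w\le1$. On a great circle through $x$, parametrized by the angle $\theta$ from $x$, the function $r$ is a trigonometric polynomial of degree at most $D$. It is bounded by $8w(x)(1+\theta^4/\eta^4)$. Markov's inequality in the variable $\tan(\theta/2)$ bounds its derivative on $|\theta|\le\eta$ by $Cw(x)/\eta$. Hence, for all $y\in S$,

$$|r(y)-r(x)|\lesssim w(x)\Big(\frac{|x-y|}\eta+\frac{|x-y|^4}{\eta^4}\Big).$$

Lemma 7 and Hölder's inequality now give $\|\mathcal K-I\|_w\le1/4$ when $C_2$ is large. Therefore $\|\mathcal K^{-1}-I\|_w\le1/3$.

The function $s=2w\pm r$ satisfies $s\ge w$ and $\|s\|_w\le3$. So $\mathcal K^{-1}s\ge0$, and

$$s=\int K(\cdot,y)\,(\mathcal K^{-1}s)(y)\,dy$$

is a sum of squares of level $\ell$. Thus $|\Lambda(r)|\le2\Lambda(w)\lesssim\kappa$, which proves (15).

**Step 2: reduce to a cubic.** If $\kappa\ge1$, then (15) with $r=p$ gives (14). Assume $\kappa\le1$.

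Let $F$ be the cubic Taylor polynomial at 0 of $v\mapsto p(v+\sqrt{1-|v|^2}\,z)$ on $z^\perp$. Bernstein's inequality bounds the $j$-th derivative of $p$ along any great circle by $d^j$. So the degree-$j$ part of $F$ is $O(|v|^j)$, and the Taylor remainder is $O(|v|^4)$ for $|v|\le1/2$. With $u=x-\langle x,z\rangle z$, it follows that

$$|p(x)-F(u)|\lesssim|x-z|^4\ \text{ on }S,\qquad F(v)\ge-C|v|^4\ \text{ on }z^\perp.$$

By (15), it suffices to bound $\Lambda F(u)$ from below.

Put $a=\Lambda(u)$ and $\Delta=u-a$. Since $|x-z|^2-|u|^2$ is a square,

$$|a|^2+\Lambda(|\Delta|^2)=\Lambda(|u|^2)\le\sqrt\kappa.$$

Write $F(a+v)=F(a)+F_1(v)+A(v,v)+T(v,v,v)$. Both $|F(a)|$ and the operator norm of $A$ are $O(1)$.

**Step 3: complete the square.** We have $F(a+v)\ge-C(\kappa+|v|^4)$. Put $E=F(a)+C_3\kappa$, with $C_3$ large. Then $\delta^4\le E\lesssim1$, and (1) gives

$$2|T(v,v,v)|\le E+2A(v,v)+C|v|^4.\tag{16}$$

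Taking $|v|=E^{1/4}$ shows that $A\succeq-C\sqrt E\,I$. So for a suitable constant $C_4$, the matrix $B=(A+C_4\sqrt E\,I)^{1/2}$ has spectrum in $[E^{1/4},C]\subseteq[\delta,C]$.

For a unit vector $v$, apply (16) to $|Bv|\,v$. This gives $|T(v,v,v)|\lesssim|Bv|$. Lemma 8, with $J\lesssim\min\{n,\log(1/\delta)\}$, yields a quadratic map $G$ with $|G(v)|\lesssim\Gamma|v|^2$ and

$$A(\Delta,\Delta)+T(\Delta,\Delta,\Delta)=|B\Delta+G(\Delta)|^2-C_4\sqrt E\,|\Delta|^2-|G(\Delta)|^2.$$

Pointwise on $S$, $|G(\Delta)|^2\lesssim\Gamma^2(|x-z|^4+\kappa)$. Using (15) and $\Lambda(\Delta)=0$, we conclude that

$$\Lambda F(u)\ge E-C_3\kappa-C_4\sqrt{E\kappa}-C\Gamma^2\kappa\ge-C'\Gamma^2\kappa.$$

This proves (14). ∎

## 6. Lower bounds and the Baldi–Kočvara conjecture

Constants now depend on the fixed instance, but not on $k$ or on the certificate.

**Lemma 9.** Fix a quartic form $q$ on $\mathbb R^N$ and constants $r_0,C_0>0$. Let $k$ be large and $0<\eta\le1/(2k)$. Suppose $f$ is a real-analytic vector-valued function on $|u|\le r_0$ such that:

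- $|f(u)|^2=q(u)+\eta^4$.
- For each real unit vector $e$, the function $w\mapsto f(we)$ extends holomorphically to $|w|\le r_0$, with norm at most $\exp(C_0k)$.

Let $f_2$ be the quadratic Taylor polynomial of $f$ at 0, and put $h(y)=\eta^{-2}f_2(\eta y)$. Then every coefficient of $|h|^2-q-1$ is $O(k\eta)$.

*Proof.* On the upper half-disc, consider $f(we)/(w+i\eta)^2$. Its norm is $O(1)$ on the real diameter and $O(\exp(C_0k))$ on the arc. The logarithm of its norm is subharmonic, and the harmonic measure of the arc at $w$ is $O(|w|)$. So its norm is $O(1)$ for $|w|\le1/k$.

By conjugation, $|f(we)|\lesssim k^{-2}$ on the whole disc $|w|\le1/k$. Cauchy's estimates give $|f(u)-f_2(u)|\lesssim k\eta^3$ for $|u|\le\eta$. Hence $|h|^2=q+1+O(k\eta)$ on the unit ball. All norms on quartic polynomials are equivalent, so the claim follows. ∎

In each application we start from a level-$k$ certificate for $p+\eta^4$ and prove $k\eta\gtrsim1$. We may assume $0<\eta\le1/(2k)$.

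Suppose $S$ contains a cube on which all $g_i$ are positive. The certificate bounds, on that cube, the vector of all polynomials that are squared in it. Bernstein's growth inequality, applied in each variable, then bounds this vector by $\exp(O(k))$ on any fixed bounded complex set. This supplies the growth hypothesis of Lemma 9. On the sphere, the same hypothesis follows from the growth of trigonometric polynomials along great circles.

### 6.1 The quartic lower bounds in Theorems 1 and 2

The Choi–Lam form

$$q=u_1^4+u_2^2u_3^2+u_3^2u_4^2+u_4^2u_2^2-4u_1u_2u_3u_4$$

is nonnegative and not SOS [12]. It is also the example used for the cube in [2]. Comparing leading forms shows that $q+1$ is not SOS.

For a polytope, restrict to its affine hull and put an interior point at the origin. Take $p=q(x_1,\dots,x_4)$ and restrict the certificate to $x=(u,0)$. Every product of the $g_i$ has an analytic square root near 0. So the certificate reads $|f|^2=q+\eta^4$, as in Lemma 9. For the sphere, take the same $p$ and use $x=(u,\sqrt{1-|u|^2},0)$.

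Lemma 9 puts $q+1$ within $O(k\eta)$ of the closed cone of SOS quartics. Hence $k\eta\gtrsim1$. ∎

### 6.2 The lower bound for $g_1g_2$ in Theorems 1 and 3

Let $x_0$ be a common zero of $g_1,g_2$ at which their gradients are independent. We allow further constraints, provided each is positive at $x_0$ or is a nonzero nonnegative combination of $g_1,g_2$.

This covers Theorem 3. It also covers a polytope of dimension at least 2, viewed in its affine hull. Take $x_0$ in the relative interior of a face of codimension 2, and let $g_1,g_2$ define the two facets containing that face.

The implicit function theorem gives an analytic map $\Psi$ with $\Psi(0)=x_0$ and $g_i(\Psi(y_1,y_2))=y_i$ for $i=1,2$. Substitute $x=\Psi(u_1^2,u_2^2)$ in a Putinar certificate for $g_1g_2+\eta^4$. We obtain

$$|f(u)|^2=u_1^2u_2^2+\eta^4,$$

where each component of $f$ is an analytic function of $(u_1^2,u_2^2)$ multiplied by $1$, $u_1$ or $u_2$. In particular, no component has a Taylor term $u_1u_2$.

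So the quadratic part of each component of $h$ in Lemma 9 has the form $\alpha y_1^2+\beta y_2^2$. Consider the coefficient functional

$$[y_1^4]+[y_2^4]-[y_1^2y_2^2].$$

Its value on $|h|^2$ is $\sum(\alpha-\beta)^2\ge0$. Its value on $y_1^2y_2^2+1$ is $-1$. Hence $k\eta\gtrsim1$. This completes the proof of Theorem 1. ∎

### 6.3 The upper bound in Theorem 3

Write $X\preceq Y$ for $Y-X\in\mathcal Q$. By the Archimedean property, we may rescale so that $s=g_1+g_2\preceq1$.

Let $\ell$ be odd, let $\tau=\ell^{-2}$, and let $T_\ell$ be the Chebyshev polynomial. Define

$$j(u)=\Big(\frac{T_\ell(u)}{\ell u}\Big)^6,\qquad b(u)=\frac{\int_0^uj}{\int_0^1j}.$$

On $[0,1]$ we have $j(u)\lesssim(1+\ell u)^{-6}$, and $j(u)\gtrsim1$ for $u\le1/\ell$. Therefore $0\le1-b(u)^2\lesssim(1+\ell u)^{-5}$.

Since $b$ is odd, $b(u)=u\rho(u^2)$ for a polynomial $\rho$. The polynomial $\psi(t)=1-t\rho(t)^2$ then satisfies $\psi(t)^2\lesssim(1+t/\tau)^{-5}$ on $[0,1]$.

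Every monomial of odd total degree in $g_1,g_2$ lies in $\mathcal Q$. So does $g_i^3(g_i-\tau)^2$. Hence

$$4g_1^2g_2^2\preceq2(g_1^4+g_2^4)\preceq\tau(g_1^3+g_2^3)+\frac{g_1^5+g_2^5}\tau\preceq\tau s^3+\frac{s^5}\tau.$$

Multiply by $\psi(s)^2$. Since $\psi(t)^2(\tau t^3+t^5/\tau)\lesssim\tau^4$ on $[0,1]$, (3) gives $g_1^2g_2^2\psi(s)^2\preceq C\tau^4$. Finally,

$$g_1g_2=g_1g_2\,s\,\rho(s)^2+g_1g_2\psi(s)\succeq g_1g_2\psi(s)\succeq-\frac{\tau^2}2-\frac{g_1^2g_2^2\psi(s)^2}{2\tau^2}\succeq-C\ell^{-4}.$$

All these certificates have degree $O(\ell)$. Together with Section 6.2, this proves Theorem 3. ∎

## References

1. D. Bertsimas, S. Shtern, B. Sturt. Two-stage sample robust optimization. *Operations Research*, 2022. arXiv:1907.07142.
2. A. Taveira Blomenhofer, S. Gribling, D. Henrion, M. Korda, P. Kumar, V. Magron, L. Slot, L. F. Vargas, J. Vera. Optimal degree bounds for sum-of-squares representations. arXiv:2610.24638.
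3. *Sharp degree bounds for Putinar certificates in terms of the positivity margin via analytic sums of squares.* arXiv:2610.26976.
4. K. Fang, H. Fawzi. The sum-of-squares hierarchy on the sphere and applications in quantum information theory. *Mathematical Programming*, 2021.
5. L. Baldi, L. Slot. Degree bounds for Putinar's Positivstellensatz on the hypercube. *SIAM J. Applied Algebra and Geometry*, 2024.
6. S. Gribling et al. Squared polynomial approximation kernels for the hypercube: improved error bounds and implications for Lasserre hierarchies. arXiv:2605.31496.
7. H. A. Tran, K.-C. Toh. On the convergence rates of moment-SOS hierarchies approximation of truncated moment sequences. arXiv:2507.00572.
8. B. Barak, P. Kothari, D. Steurer. Quantum entanglement, sum of squares, and the log rank conjecture. *STOC*, 2017.
9. C. Fefferman, D. H. Phong. On positivity of pseudo-differential operators. *PNAS*, 1978.
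10. A. J. Hoffman. On approximate solutions of systems of linear inequalities. *J. Research Nat. Bureau of Standards*, 1952.
11. G. Szegő. *Orthogonal Polynomials.* AMS, 4th edition, 1975.
12. M.-D. Choi, T.-Y. Lam. Extremal positive semidefinite forms. *Mathematische Annalen*, 1977.
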